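# The absorbing phase of parity-preserving particle systems in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently small, finite-range, type-symmetric perturbation of the voter model on $\mathbb Z$ that keeps the constant configurations absorbing has no coexistence. It clusters at rate $t^{-1/2}$, dies out from finite configurations and has a tight interface. This proves the existence of the noncoexistence phase conjectured by Sturm and Swart for the Neuhauser–Pacala, affine and rebellious voter models. We also prove that finite-range branching annihilating random walks with an even number of offspring die out when the branching rate is small, for any positive annihilation rate. This is the inactive phase predicted by Cardy and Täuber.

## 1. Introduction

### 1.1 The problem

Let $q$ be a probability distribution on $\{-R,\dots,R\}\setminus\{0\}$ whose support generates the group $\mathbb Z$. In the voter model on $\{0,1\}^{\mathbb Z}$, the spin at $x$ flips at rate
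$$f(x,\xi)=\sum_y q(y)\,1\{\xi(x+y)\ne\xi(x)\}.$$
For uniform $q$ and $R\ge2$, the neutral *Neuhauser–Pacala model* [NP] has flip rate $f(1-f+\alpha f)$, and the *affine voter model* has flip rate $\alpha f+(1-\alpha)1_{f>0}$. The *rebellious voter model* has flip rate
$$\alpha\big(1_{\xi(x-1)\ne\xi(x)}+1_{\xi(x)\ne\xi(x+1)}\big)+(1-\alpha)\big(1_{\xi(x-2)\ne\xi(x-1)}+1_{\xi(x+1)\ne\xi(x+2)}\big).$$
All three are voter models at $\alpha=1$, and favour the locally rare type for $\alpha<1$.

Sturm and Swart [SS1, §2.1 and Question Q4] conjectured that these models exhibit noncoexistence, extinction and interface tightness for $\alpha$ above a critical value less than one.

The duals of these models are branching annihilating random walks that preserve the parity of the number of particles. Cardy and Täuber [CT] predicted by field-theoretic methods that on $\mathbb Z$ such walks have an inactive phase at small branching rate, where they behave like annihilating walks. Benitez and Wschebor [BW] later argued that the pure annihilation fixed point is unstable.

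A proof faces two obstacles. Branching annihilating walks are not monotone, and their extinction is only polynomially fast.

### 1.2 Previous results

The opposite phase is known to exist. Coexistence for small $\alpha$ is proved in [NP] for the Neuhauser–Pacala model and in [SS1, Theorem 4] for the rebellious model. Blath, Etheridge and Meredith [BEM] proved survival of the Cardy–Täuber model at large branching rate.

To my knowledge, the absorbing phase has been established only for models with special structure.

- Sudbury [Su] proved extinction for nearest-neighbour walks with instant annihilation and one offspring on each side of the parent. That model dies out at every branching rate. Blath and Kurt [BK] and Nagy [N] obtained phase transitions for modifications of it.
- Andjel, Liggett and Mountford [ALM] proved clustering for certain threshold voter models.
- Interface tightness is known for linear voter models, possibly with swapping [CD, BFMP, SS2]. Balázs and Nagy [BN] extended this to variants of Sudbury's model whose rates satisfy certain structural inequalities.
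- For a class of cancellative systems, Swart [Sw] proved that a strong form of interface tightness would imply noncoexistence.
- Newman, Ravishankar and Schertzer [NRS] found scaling limits of one-dimensional voter model perturbations whose strength tends to zero.

For the three models above, the evidence for noncoexistence at any fixed $\alpha<1$ was heuristic or numerical [SS1, SV].

### 1.3 Results

Call a spin system *admissible* if its flip rates $c(x,\xi)\ge0$ are translation invariant, depend only on $\xi(x-R),\dots,\xi(x+R)$, and satisfy
$$c(x,1-\xi)=c(x,\xi),\qquad c(x,\mathbf 0)=0.$$
We do not assume monotonicity, cancellativity or left–right symmetry. Let $I(\xi)=\#\{x:\xi(x)\ne\xi(x+1)\}$ be the number of interfaces, and let $H_i=1_{(-\infty,i]}$.

**Theorem 1.** *There are $\varepsilon_0>0$ and $C<\infty$, depending only on $q$ and $R$, such that the following hold for every admissible system with $\sup|c-f|\le\varepsilon_0$ and all $t\ge0$.*

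*(a) From every initial configuration,*
$$P(\xi_t(x)\ne\xi_t(y))\le C|x-y|(1+t)^{-1/2}.$$
*In particular, every invariant law is a mixture of $\delta_{\mathbf 0}$ and $\delta_{\mathbf 1}$. The rate is sharp: from the product law of density $\theta$,*
$$P(\xi_t(0)\ne\xi_t(1))\ge C^{-1}\theta(1-\theta)(1+t)^{-1/2}.$$

*(b) If $\xi_0$ has $n$ ones, then $P(\xi_t\ne\mathbf 0)\le Cn(1+t)^{-1/2}$.*

*(c) If $\xi_0=H_0$, then $EI(\xi_t)\le C$. The state $H_0$ is positive recurrent for the process modulo translations.*

Next consider particles on $\mathbb Z$ that jump by $y$ at rate $q(y)$. At rate $\varepsilon$, each particle gives birth to an even number, less than $k$, of new particles within distance $R$. Their number and displacements have an arbitrary fixed joint law. Each pair of particles on the same site annihilates at rate $\lambda\in(0,\infty]$. The Cardy–Täuber model is the case of on-site births and $\lambda<\infty$.

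**Theorem 2.** *There are $\varepsilon_0>0$ and $C<\infty$, depending only on $q,R,k,\lambda$, such that the following hold for $\varepsilon\le\varepsilon_0$ and all $t\ge 0$.*

*(a) Started from particles at $x_1,\dots,x_{2n}$, the system is nonempty at time $t$ with probability at most*
$$C(1+t)^{-1/2}\sum_{i=1}^n(1+|x_{2i}-x_{2i-1}|).$$
*Started from $\{0,1\}$, this probability is at least $C^{-1}(1+t)^{-1/2}$.*

*(b) Started from one particle, the expected population is at most $1+C\varepsilon$. After a branching, the time to return to one particle has a finite moment of order $5/4$. In particular the one-particle state is positive recurrent modulo translations.*

*(c) Started from any finite configuration with at most $n$ particles per site, the expected number of particles at a given site is at most $Cn(1+t)^{-1/2}$.*

Theorem 1 applies to all three models of §1.1 for $\alpha$ near $1$, after halving the rates of the rebellious model. Together with [NP, SS1, BEM], the theorems show that the Neuhauser–Pacala, rebellious and Cardy–Täuber models on $\mathbb Z$ each have both phases. We do not prove that a single critical point separates the phases.

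### 1.4 Method

The starting point is Chen's Duhamel estimate [C, Proposition 5.3]. For suitable local observables, it bounds the effect of a voter model perturbation of strength $\varepsilon$ by
$$C\varepsilon\int_0^tP(M>s)\,ds,$$
where $M$ is the meeting time of two nearby ancestral lineages. The perturbation is charged only while the relevant lineages are apart. On $\mathbb Z$, however, this integral grows like $\sqrt t$.

We make two changes. First, type symmetry erases a branching event as soon as its offspring have merged into *two* lineages. So the relevant time is the first meeting among *three* lineages. For random walks this time has the integrable tail $t^{-3/2}$.

Second, these lineages branch too, so we apply the estimate to the perturbed lineages themselves. If the time needed to erase a branching has a moment of order $5/4$, the perturbed lineages are martingales with moments of order $5/2$. A Lyapunov function then gives back the moment of order $5/4$, with a bound independent of $\varepsilon$. A continuity argument closes this loop.

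The genealogy we use is a version of the dual in [CDP]. The picture of odd clusters that look like single particles on large scales is from [CT]. Lemma 4 follows the Lyapunov approach to passage-time moments of [AIM]. Deducing interface tightness from a bound on the number of interfaces is an idea of [SS2].

## 2. The genealogy

Call a Boolean function $F$ *neutral* if $F(0,\dots,0)=0$ and $F(1-z)=1-F(z)$. Neutrality is preserved by composition and by identifying variables. The values at $(0,0)$ and $(1,1)$ are fixed, and the value at $(0,1)$ determines the value at $(1,0)$. Hence
$$\text{a neutral function of at most two variables equals one of its variables.}\tag{2.1}$$

Fix $k\ge3$, $\lambda\in(0,\infty]$ and $\varepsilon\in[0,1]$. Fix also a probability law on *rules* $(F;y_1,\dots,y_k)$, where $F:\{0,1\}^k\to\{0,1\}$ is neutral and $|y_i|\le R$. The *genealogy* is the following finite particle system on $\mathbb Z$, with filtration $(\mathcal F_t)$.

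- Each particle jumps by $y$ at rate $q(y)$.
- At rate $\varepsilon$, a particle at $x$ samples a rule and is replaced by $k$ children at $x+y_1,\dots,x+y_k$.
- Each pair on the same site merges into one particle at rate $\lambda$, instantly if $\lambda=\infty$.

The system is *consistent*: the descendants of any set of particles evolve as a copy of the system started from that set. This holds because merging with an outside particle does not change a particle's law of motion.

Attach a Boolean variable to each particle. For a particle $u$ alive at time $s$, define a function $\Phi^u_t$, $t\ge s$, of the variables of the particles alive at time $t$. Initially it is the variable of $u$. At a merger, identify the two variables. At a branching, replace the parent's variable by $F$ of the children's variables. Each $\Phi_t^u$ is neutral, and once two of these functions are equal they remain equal.

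Let $A^u_t$ be the nonempty set of particles on whose variables $\Phi^u_t$ actually depends. Say that $u$ is *resolved* at time $t$ if $|A^u_t|=1$. In that case $\Phi^u_t$ is the variable of a single particle, the *representative* of $u$. We write $\Phi^x_t$ and $A^x_t$ for a particle started at site $x$.

An *excursion* of $u$ begins when $u$ is resolved and its representative branches. It ends as soon as $u$ is resolved again. Let $\tau\ge0$ be its duration and $J$ the resulting displacement of the representative. If the children are $u_1,\dots,u_k$, then from the branching onwards
$$\Phi^u_t=F(\Phi_t^{u_1},\dots,\Phi_t^{u_k}).\tag{2.2}$$

Unless stated otherwise, constants $c,C$ depend only on $q,R,k,\lambda$. Put $\bar q=\sum yq(y)$ and $\varsigma^2=\sum y^2q(y)$. BDG stands for the Burkholder–Davis–Gundy inequality.

## 3. Two martingale lemmas

In this section $p\in(1,3/2)$ is arbitrary.

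**Lemma 3.** *(i) Let $Z_n\ge0$ be adapted to $(\mathcal G_n)$, with $E[Z_n^p\mid\mathcal G_{n-1}]\le K$. Then for every stopping time $\nu$,*
$$E\Big(\sum_{n=1}^{\nu}Z_n\Big)^p\le5K\,E\nu^p.$$

*(ii) If a counting process $\nu_t$ has intensity at most $\theta\le1$, then $E\nu_\sigma^p\le5\theta\,E(1+\sigma)^p$ for every stopping time $\sigma$.*

*Proof.* By monotone convergence we may take the stopping times bounded. We use Young's inequality in the form $pab^{p-1}\le a^p+\frac12b^p$.

(i) The partial sums $S_n$ satisfy $S_n^p-S_{n-1}^p\le pS_{n-1}^{p-1}Z_n+pZ_n^p$. Therefore
$$ES_\nu^p\le pK^{1/p}E[\nu S_\nu^{p-1}]+pKE\nu\le\tfrac52KE\nu^p+\tfrac12ES_\nu^p.$$

(ii) Since $(n+1)^p-n^p\le p+pn^{p-1}$,
$$E\nu_\sigma^p\le\theta E[p\sigma+p\sigma\nu_\sigma^{p-1}]\le\tfrac52\theta E(1+\sigma)^p+\tfrac12E\nu_\sigma^p.\qquad\blacksquare$$

For $y\in\mathbb R^3$ let $\operatorname{gap}(y)=\min_{i\ne j}|y_i-y_j|$ and $\operatorname{diam}(y)=\max_{i,j}|y_i-y_j|$.

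**Lemma 4 (three lineages).** *There is $\omega=\omega(p,\varsigma)>0$ with the following property. Let $(Y_n)$ be a $(\mathcal G_n)$-martingale in $\mathbb R^3$ and let $N$ be a stopping time. Let $M,a_0<\infty$, and let $\kappa:[0,\infty)\to(0,1]$ be nonincreasing. Suppose that on $\{N>n\}$, conditionally on $\mathcal G_n$, the following hold for $W=Y_{n+1}-Y_n$.*

*(i) $E|W|^{2p}\le M$.*

*(ii) If $\operatorname{gap}(Y_n)\ge a_0$, then $|E(v\cdot W)^2-\varsigma^2|\le\omega$ for every unit vector $v\perp(1,1,1)$.*

*(iii) $P(N=n+1)\ge\kappa(\operatorname{gap}(Y_n))$.*

*Then $E[N^p\mid\mathcal G_0]\le C(1+\operatorname{diam}Y_0)^{2p}$, where $C=C(p,\varsigma,M,a_0,\kappa)$.*

*Proof.* Project $Y_n$ and $W$ onto the plane $(1,1,1)^\perp$. Identify this plane with $\mathbb C$ so that the three lines $\{y_i=y_j\}$ form the set $\{\operatorname{Im}z^3=0\}$. Write $r=|z|$, and let $a\le r$ be the distance from $z$ to these lines. Since $a=\operatorname{gap}/\sqrt2$, we may rescale $a_0$ and $\kappa$ and use $a$ in (ii) and (iii). Put
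$$\gamma=2p/3<1,\qquad U(z)=|\operatorname{Im}z^3|^\gamma,\qquad Q(z)=(1+r^2)^\gamma.$$

*Step 1: away from the lines.* The function $|\operatorname{Im}z^3|$ is four times the product of the distances to the three lines. The two larger distances lie in $[r/2,r]$. So $U\asymp a^\gamma r^{2\gamma}$. For $a>0$, on the disc of radius $a/2$ about $z$,
$$|D^jU|\le Ca^{\gamma-j}r^{2\gamma},\qquad j\le3.$$
Put $G=a^{\gamma-2}r^{2\gamma}$, and note that $G\ge r^{2p-2}$. Since $\operatorname{Im}z^3$ is harmonic,
$$\Delta U(z)=-9\gamma(1-\gamma)r^4|\operatorname{Im}z^3|^{\gamma-2}\le-cG.$$

For every $w$, the error in the second-order Taylor expansion of $U(z+w)$ about $z$ is at most
$$C(r/a)^{2\gamma}|w|^{2p}=CGa^{2-2p}|w|^{2p}.$$
For $|w|\le a/2$, this follows from the bound on $D^3U$. For $|w|>a/2$, each of the three Taylor terms obeys this bound separately. So does $U(z+w)$, because
$$U(z+w)\le C(a+|w|)^\gamma(r+|w|)^{2\gamma}.\tag{3.1}$$

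Diagonalise the Hessian and use $EW=0$, (i) and (ii). For $a\ge a_0$ this gives
$$EU(z+W)-U(z)\le G\,(-c\varsigma^2+C\omega+CMa^{2-2p}),$$
where $c,C$ depend only on $p$. Fix $\omega$ small, and then $a_1\ge\max(a_0,1)$ large, so that
$$EU(z+W)-U(z)\le-c_1r^{2p-2}\qquad\text{if }a\ge a_1.\tag{3.2}$$

*Step 2: near the lines.* By Jensen's inequality, for every $z$,
$$EQ(z+W)\le(1+r^2+E|W|^2)^\gamma\le Q(z)+C_1.\tag{3.3}$$
Let $a<a_1$. By (3.1) and (i), $EU(z+W)\le C_2Q(z)$. Choose $w_0$ with $Mw_0^{-2p}\le\kappa(a_1)/2$. Then the event $\{N=n+1,\ |W|\le w_0\}$ has probability at least $\kappa(a_1)/2$. Consequently
$$E[Q(z+W);N=n+1]\ge c_2Q(z).\tag{3.4}$$

*Step 3: a supermartingale.* Let $B=(C_2+1)/c_2$. Choose $r_1\ge a_1$ with $c_1r_1^{2p-2}\ge2BC_1$, and let $B'=BC_1/\kappa(r_1)$. Define
$$V_n=\big(U(Y_n)+BQ(Y_n)+B'\big)1_{N>n}.$$
If $a\le r_1$, the expected loss of the term $B'$ is at least $B'\kappa(a)\ge BC_1$. This cancels the gain allowed by (3.3). Hence on $\{N>n\}$ the conditional drift of $V_n$ is at most

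- $C_2Q-Bc_2Q=-Q$, if $a<a_1$;
- $-c_1r^{2p-2}$, if $a\ge a_1$ and $r\le r_1$;
- $-c_1r^{2p-2}+BC_1\le-\frac12c_1r^{2p-2}$, if $a\ge a_1$ and $r>r_1$.

Write $r_n=|Y_n|$. Since $2\gamma\ge2p-2$, we obtain
$$E[V_{n+1}\mid\mathcal G_n]\le V_n-c(1+r_n)^{2p-2}1_{N>n},\qquad 0\le V_n\le C(1+r_n)^{2p}.\tag{3.5}$$

*Step 4: moments of $N$.* By (3.5) and the concavity of $x^{1/p}$,
$$E[V_{n+1}^{1/p}\mid\mathcal G_n]\le V_n^{1/p}-c1_{N>n}.$$
So $E[N-n\mid\mathcal G_n]\le C(1+r_n)^2$ on $\{N>n\}$. Now $N^p\le p\sum_{n<N}(N-n)^{p-1}$. Conditional Jensen and (3.5) give
$$E[N^p\mid\mathcal G_0]\le C\,E\Big[\sum_{n<N}(1+r_n)^{2p-2}\,\Big|\,\mathcal G_0\Big]\le CV_0.\qquad\blacksquare$$

We will check (ii) as follows. Let $W^0$ be the increment over unit time of three independent $q$-walks, so that $E(v\cdot W^0)^2=\varsigma^2$ for $v$ as in (ii). Suppose $W$ satisfies (i), and $W-W^0$ is a multiple of $(1,1,1)$ outside an event of probability $\pi$. Then Hölder's inequality gives
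$$|E(v\cdot W)^2-\varsigma^2|\le C(M,p,q)\,\pi^{1-1/p}.\tag{3.6}$$

Coalescing walks, which are the case $\varepsilon=0$, have two elementary properties.

- **(R1)** Two walks at distance at most $a$ merge within unit time with probability at least some $\kappa_0(a)>0$. This uses that $\lambda>0$ and that the support of $q$ generates $\mathbb Z$.
- **(R2)** Three walks with gap at least $a$ agree with independent walks for unit time, except with probability $\pi(a)$, where $\pi(a)\to0$ as $a\to\infty$.

So Lemma 4 applies, for every $p\in(1,3/2)$, to three centred coalescing walks observed at integer times. Here $N$ is the first integer time by which two of them have merged.

## 4. The main estimate

From now on $p=5/4$. In this section we assume $\varepsilon>0$. When $\varepsilon=0$ no excursions occur, and Lemmas 6 and 7 below are immediate.

### 4.1 A cutoff and a moving frame

To make all moments finite in advance, let time run over $\mathbb R$ and **switch branching off at times $t\ge0$**. The resulting process on $[-t,0]$ is a copy of the original one on $[0,t]$. For $s\le0$, let $P_s$ be the law of the system started by a particle that branches at site $0$ at time $s$.

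**Lemma 5.** *Let $p'=7/5$. Then $E_s[\tau^{p'}+|J-\bar q\tau|^{2p'}]$ is locally bounded in $s\le0$. The law of $(\tau,J)$ under $P_s$ is continuous in $s$ in total variation.*

*Proof.* Let $n$ be the number of particles at time $0$, and let $d$ be the largest distance from the origin reached by then. By comparison with a branching random walk, all moments of $n$ and $d$ are locally bounded in $s$.

After time $0$ the particles follow coalescing walks $B^1,\dots,B^n$. Let $\zeta$ be the first nonnegative integer time at which at most two particles remain. Applying Lemma 4 to each triple gives
$$E[\zeta^{p'}\mid\mathcal F_0]\le Cn^3(1+d)^{2p'}.\tag{4.1}$$
By (2.1), $\tau\le|s|+\zeta$. Also
$$|J-\bar q\tau|\le d+|\bar qs|+\sum_{i\le n}\sup_{0\le t\le\zeta}|B^i_t-B^i_0-\bar qt|.$$
The moment bound now follows from BDG and Lemma 3(ii), applied conditionally on $\mathcal F_0$.

Finally, shift the systems under $P_s$ and $P_{s'}$ so that both start at time $0$. They can be coupled to agree unless a branching occurs between times $|s|$ and $|s'|$. This has probability $O(|s-s'|)$, locally uniformly. $\blacksquare$

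Next we remove the common drift of the lineages. Let $m(t)=\bar qt+\mu(t)$, where $\mu=0$ on $[0,\infty)$ and, for $s\le0$,
$$\mu(s)=-\varepsilon\int_s^0b(t)\,dt,\qquad b(t)=E_t\big[J-\bar q\tau-\mu(t+\tau)+\mu(t)\big].$$
This is a linear Volterra equation. Changing $\mu$ by at most $\eta$ on $[t,0]$ changes $b(t)$ by at most $2\eta$. So Picard iteration gives a unique continuous solution. For left–right symmetric models, $m=0$.

When $u$ is resolved, let $X^u_t$ be the position of its representative minus $m(t)$. An excursion begun at time $s$ changes $X^u$ by
$$\tilde J=J-m(s+\tau)+m(s).$$
By construction,
$$E_s\tilde J=b(s),\qquad m'(t)=\bar q+\varepsilon b(t)1_{t<0}\quad\text{for a.e. }t.\tag{4.2}$$

Define
$$\phi(s)=E_s\big[(1+\tau)^p+|\tilde J|^{2p}\big].$$
By Lemma 5 and uniform integrability, $\phi$ is finite and continuous on $(-\infty,0]$. Fix $\delta\in(0,1)$ by $k(25\delta)^{1/p}=\frac12$, and consider the hypothesis
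$$\varepsilon\phi(t)\le\delta\quad\text{for all }t\in(s,0).\tag{$*_s$}$$
We will show that $(*_s)$ implies a bound on $\phi(s)$ that does not depend on $\varepsilon$ or $s$.

### 4.2 Lineages under the hypothesis

The next two lemmas allow any finite set of other particles to be present.

**Lemma 6.** *Assume $(*_s)$. Let $s\le T\le T'$ be finite stopping times, and let $u$ be resolved at $T$. Take all expectations conditionally on $\mathcal F_T$, and suppose that $L=E(1+T'-T)^p$ is finite.*

*(a) The durations $\tau_1,\dots,\tau_\nu$ of the excursions of $u$ begun in $(T,T']$ satisfy*
$$E\Big(\sum_{n\le\nu}(1+\tau_n)\Big)^p\le25\delta L.$$

*(b) There is a random variable $\hat X$ with $E\hat X=0$ and $E|\hat X|^{2p}\le CL$, such that $\hat X=X^u_{T'}-X^u_T$ whenever $u$ is resolved at $T'$.*

*Proof.* Let $S_1<S_2<\cdots$ be the starting times of the excursions after $T$. If $S_n=\infty$, all terms indexed by $n$ are taken to be zero. Let $\iota_t$ be the indicator that $u$ is resolved just before time $t$. The times $S_n$ have intensity $\varepsilon\iota_t1_{t<0}$, so Lemma 3(ii) gives
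$$E\nu^p\le5\varepsilon L.\tag{4.3}$$

Put $\mathcal G_n=\mathcal F_{S_{n+1}-}$. The $n$th excursion ends before $S_{n+1}$, so $(\tau_n,\tilde J_n)$ is $\mathcal G_n$-measurable. By consistency and the strong Markov property, its law given $\mathcal G_{n-1}$ is its law under $P_{S_n}$. Moreover $\{\nu\le n\}=\{T'<S_{n+1}\}\in\mathcal G_n$. Lemma 3(i) with $K=\delta/\varepsilon$, together with (4.3), proves (a).

For (b), let $\Sigma$ be the sum of the random walk jumps made by the representative at times $t\in(T,T']$ with $\iota_t=1$. Set
$$\hat X=\sum_{n\le\nu}\big(\tilde J_n-b(S_n)\big)+\Big[\sum_{n\le\nu}b(S_n)-\int_T^{T'}\varepsilon\iota_t b(t)1_{t<0}\,dt\Big]+\Big[\Sigma-\int_T^{T'}\bar q\,\iota_t\,dt\Big].$$
By (4.2), this equals $X^u_{T'}-X^u_T$ when $u$ is resolved at $T'$.

Each of the three terms is a stopped martingale, the first for $(\mathcal G_n)$ and the other two for $(\mathcal F_t)$. In each case the quadratic variation has $p$th moment at most $CL$:

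- For the first term, use Lemma 3(i) with $K=4^p\delta/\varepsilon$, and (4.3).
- For the second, use $|b(S_n)|^{2p}\le\delta/\varepsilon$ and (4.3).
- For the third, the jumps have size at most $R$ and intensity at most $1$, so Lemma 3(ii) applies.

BDG gives the moment bound. It also gives uniform integrability, and hence mean zero. $\blacksquare$

Now take at most $k$ particles $u_i$, not necessarily distinct, alive at a deterministic time $T_0\ge s$. Let $T_{n+1}$ be the first time in $T_n+\{1,2,\dots\}$ at which **all** the $u_i$ are resolved.

**Lemma 7.** *Assume $(*_s)$. Conditionally on $\mathcal F_{T_n}$, the following hold.*

*(a) $E(1+T_{n+1}-T_n)^p\le4^p$.*

*(b) Each increment $X^{u_i}_{T_{n+1}}-X^{u_i}_{T_n}$ has mean zero and $2p$th absolute moment at most $C$.*

*(c) The step can be coupled with coalescing walks started from the representatives, and with an independent event of probability $e^{-k\varepsilon}$. On this event, $T_{n+1}=T_n+1$ and the representatives follow those walks.*

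*Proof.* For an integer $l\ge1$ let $\rho=\min(T_{n+1}-T_n,\,l)$. Each of the times $T_n+1,\dots,T_n+\rho-1$ lies in an excursion of some $u_i$ begun in $(T_n,T_n+\rho]$. An excursion of duration $\tau$ contains at most $1+\tau$ of these times. By Lemma 6(a) and Minkowski's inequality,
$$\|1+\rho\|_p\le2+k(25\delta)^{1/p}\|1+\rho\|_p=2+\tfrac12\|1+\rho\|_p.$$
This uses no independence between the $u_i$. Letting $l\to\infty$ proves (a), and then (b) follows from Lemma 6(b).

For (c), dominate the first branching of the representatives by an independent Poisson clock of rate $k\varepsilon$. Take the event that this clock does not ring for one unit of time. $\blacksquare$

### 4.3 Closing the loop

**Proposition 8.** *There are $K<\infty$ and $\varepsilon_1>0$, depending only on $q,R,k,\lambda$, such that if $\varepsilon\le\varepsilon_1$, then $\phi(s)\le K$ and $(*_s)$ holds for every $s\le0$.*

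*Proof.* First assume $(*_s)$. Work under $P_s$, conditionally on the rule used at time $s$. Let $u$ be the parent and $u_1,\dots,u_k$ its children. Define the times $T_n$ for the children, with $T_0=s$.

Fix three children. Let $Y_n\in\mathbb R^3$ be their values of $X$ at time $T_n$, and let $N'$ be the first $n$ at which two of them have the same representative. We check the hypotheses of Lemma 4.

- By Lemma 7(b), $Y_n$ is a martingale satisfying (i), with $M$ independent of $\varepsilon$ and $s$.
- By Lemma 7(c) and (R2), the estimate (3.6) applies with $\pi=k\varepsilon+\pi(a_0)$, since the moving frame shifts all coordinates equally. So (ii) holds once $a_0$ is large and $\varepsilon$ is small, uniformly in $s$.
- By Lemma 7(c) and (R1), condition (iii) holds with $\kappa=e^{-k}\kappa_0$.

Since $\operatorname{diam}Y_0\le2R$, we get $E(N')^p\le C$.

Let $N$ be the maximum of $N'$ over all triples of children. Then $EN^p\le C$. Lemmas 3(i) and 7(a) give
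$$E(1+T_N-s)^p\le C.\tag{4.4}$$
At time $T_N$ all the children are resolved, and they have at most two distinct representatives. By (2.1) and (2.2), the parent $u$ is then resolved, and its representative is one of these. Therefore $s+\tau\le T_N$, and
$$|\tilde J|\le R+\sum_{i\le k}|X^{u_i}_{T_N}-X^{u_i}_s|+|X^u_{T_N}-X^u_{s+\tau}|.$$
By Lemma 6(b) and (4.4), every term on the right has bounded $2p$th moment. We have shown that, for all small $\varepsilon$,
$$(*_s)\ \Longrightarrow\ \phi(s)\le K,\tag{4.5}$$
with $K$ independent of $\varepsilon$ and $s$.

Now require also $\varepsilon K<\delta$. Suppose that the closed set $\{s\le0:\varepsilon\phi(s)\ge\delta\}$ is nonempty, and let $s$ be its largest element. Then $(*_s)$ holds, vacuously if $s=0$. By (4.5), $\varepsilon\phi(s)<\delta$, which is a contradiction. So $(*_s)$ holds for all $s$, and (4.5) gives $\phi\le K$. $\blacksquare$

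From now on $\varepsilon\le\varepsilon_1$, so Lemmas 6 and 7 apply for every starting time. For the system without cutoff, Proposition 8 gives $E(1+\tau\wedge t)^p\le\phi(-t)\le K$ for all $t$. Hence
$$E(1+\tau)^{5/4}\le K,\qquad h(t):=P(\tau>t)\le K(1+t)^{-5/4}.\tag{4.6}$$

## 5. Consequences for the genealogy

### 5.1 Two lineages

In the system with cutoff, take particles $u,v$ at distance $d$ at time $T_0$, and define the times $T_n$ for this pair. Then $D_n=X^u_{T_n}-X^v_{T_n}$ is an integer-valued martingale. Let $N$ be the first $n$ at which the two representatives are the same particle. Thus $D_n=0$ for $n\ge N$.

**Lemma 9.** *For every finite $(\mathcal F_{T_n})$-stopping time $n_*$, we have $E|D_{n_*}|\le C(1+d)$. Moreover,*
$$P(\Phi^u_{T_0+t}\ne\Phi^v_{T_0+t})\le C(1+d)(1+t)^{-1/2}.\tag{5.1}$$
*The bound (5.1) also holds without cutoff.*

*Proof.* Let $W=D_{n+1}-D_n$. On $\{N>n\}$, Lemma 7 gives, conditionally on $\mathcal F_{T_n}$,
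$$EW=0,\qquad E|W|^{5/2}\le C,\qquad P(|W|\ge1)\ge c.$$

Let $\psi(x)=|x|+|x|^{3/4}$. For $|x|\ge1$, the error in the second-order Taylor expansion of $\psi(x+w)$ is at most $C|x|^{-3/2}|w|^{5/2}$. To see this, treat $|w|\le|x|/2$ and $|w|>|x|/2$ separately, as in Lemma 4. Thus
$$E\psi(x+W)-\psi(x)\le-c|x|^{-5/4}+C|x|^{-3/2},$$
which is negative for $|x|$ larger than some constant $a_2$.

For $|x|\le a_2$, the quantity $E\psi(x+W)$ is bounded, and $N=n+1$ with probability at least $e^{-k}\kappa_0(a_2)$. So $(\psi(D_n)+B)1_{N>n}$ is a nonnegative supermartingale for a large constant $B$. It dominates $|D_n|$, which proves the first claim.

For $\ell\ge1$ let $\chi(x)=\sqrt{\ell^2+x^2}-\ell$. This function is convex, satisfies $0\le\chi(x)\le|x|$, and has $\chi''\ge c/\ell$ on $[-2\ell,2\ell]$. So $\chi(D_j)$ is a submartingale whose drift is at least $c/\ell$ on $\{N>j,\ |D_j|\le\ell\}$. By the first claim,
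$$\sum_jP(N>j,\ |D_j|\le\ell)\le C(1+d)\ell,\qquad P(|D_j|>\ell)\le C(1+d)/\ell.$$
Taking $\ell=\sqrt n$ gives $E[N\wedge n]\le C(1+d)\sqrt n$. By Lemma 7(a),
$$P(T_N-T_0>t)\le P(N>n)+t^{-1}E[T_{N\wedge n}-T_0]\le(n^{-1}+4t^{-1})\,E[N\wedge n].$$
For $t\ge1$, take $n=\lceil t\rceil$ to get (5.1). For $t<1$ the bound is trivial. Choosing $T_0=-t$ removes the cutoff. $\blacksquare$

### 5.2 The Duhamel inequality

In this subsection there is no cutoff. For an excursion of a particle $u$ begun at time $0$, put $g(t)=E[|A^u_t|;\tau>t]$. This is locally bounded, by comparison with a branching process.

For any particle $u$ alive at time $0$ and any stopping time $\zeta\le\infty$,
$$E[|A^u_t|;\zeta>t]\le P(\zeta>t)+\varepsilon\int_0^tP(\zeta>s)\,g(t-s)\,ds.\tag{5.2}$$
To prove this, note that at time $t$ the particle $u$ is either resolved or in an excursion. Hence
$$|A^u_t|1_{\zeta>t}\le1_{\zeta>t}+\sum_n1_{S_n\le t\wedge\zeta}\,|A^u_t|\,1_{S_n+\tau_n>t}.$$
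Conditioning the $n$th summand on $\mathcal F_{S_n-}$ gives $1_{S_n\le t\wedge\zeta}\,g(t-S_n)$. The times $S_n$ have intensity at most $\varepsilon$, and (5.2) follows.

**Lemma 10.** *If $\varepsilon$ is small enough, the following hold for all $t\ge0$.*

*(a) $E|A^0_t|\le1+C\varepsilon$.*

*(b) Start one particle at each site of a finite set $\Lambda$. The expected number of particles of $\bigcup_{x\in\Lambda}A^x_t$ at any given site is at most $C(1+t)^{-1/2}$.*

*(c) There is an integer $1\le d\le C\sqrt{1+t}$ such that, with probability at least $1/2$, the particles started at $0$ and $d$ are both resolved at time $t$ and have representatives on different sites.*

*Proof.* Splitting the integral at $t/2$ shows that, for $0\le\beta\le p$,
$$\int_0^t(1+s)^{-\beta}(1+t-s)^{-p}\,ds\le C(1+t)^{-\beta}.\tag{5.3}$$
By (2.2), $A^u_t\subset\bigcup_iA_t^{u_i}$. Applying (5.2) to each child, with $\zeta=\tau$, gives
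$$g\le kh+k\varepsilon\,h*g.$$
By (4.6) and (5.3), the finite quantity $G_T=\sup_{t\le T}(1+t)^pg(t)$ satisfies $G_T\le C+C\varepsilon G_T$. So for small $\varepsilon$,
$$g(t)\le C(1+t)^{-p}.$$

(a) Take $\zeta=\infty$ in (5.2).

(b) Let $\zeta$ be the first time at which $\Phi^0$ and $\Phi^1$ are equal. By (5.1)–(5.3),
$$E[|A^1_t|;\Phi_t^0\ne\Phi_t^1]\le C(1+t)^{-1/2}.\tag{5.4}$$
By consistency we may enlarge $\Lambda$ to $\{-n,\dots,n\}$, with $n$ arbitrarily large. Then
$$\bigcup_{x\in\Lambda}A^x_t\subset A_t^{-n}\cup\bigcup_{x>-n:\ \Phi_t^x\ne\Phi_t^{x-1}}A^x_t.$$
The expected number of particles of $A_t^{-n}$ at a fixed site tends to $0$ as $n\to\infty$. By translation invariance, the expected contributions of the other sets at that site sum to at most the left side of (5.4).

(c) By (a), each of the two particles is unresolved with probability at most $C\varepsilon\le1/8$. Apply Lemma 6(b) on the time interval $[-t,0]$, and take $d=\lceil C'\sqrt{1+t}\,\rceil$ with $C'$ large. Markov's inequality gives $P(|\hat X|\ge d/2)\le1/8$ for each of the two particles. Outside these four events, the conclusion holds. $\blacksquare$

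## 6. Proofs of the theorems

### 6.1 Theorem 2

We may assume $k\ge3$. Represent a birth of $2j$ particles by the rule
$$F(z)=z_1\oplus\cdots\oplus z_{2j+1},$$
where $\oplus$ is addition modulo $2$. Here $y_1=0$ stands for the parent, and $y_2,\dots,y_{2j+1}$ are the displacements of the offspring. The remaining inputs are unused. This $F$ is neutral because $2j+1$ is odd.

The sum modulo $2$ of the functions $\Phi^u_t$ over all initial particles is the sum of the variables of some set $\eta_t$ of particles. When two members of $\eta_t$ merge, their variables cancel. When a member merges with a non-member, the positions of $\eta_t$ do not change. So $\eta_t$ is the branching annihilating random walk.

(a) If the initial particles at $x_{2i-1}$ and $x_{2i}$ have equal functions for every $i$, then $\eta_t=\emptyset$. The upper bound follows from (5.1). Started from $\{0,1\}$, the survival probability equals $P(\Phi^0_t\ne\Phi^1_t)$. With $d$ as in Lemma 10(c), a union bound and translation invariance give
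$$d\,P(\Phi^0_t\ne\Phi^1_t)\ge P(\Phi^0_t\ne\Phi^d_t)\ge\tfrac12.$$

(b) Started from one particle, $\eta_t=A_t^0$. Apply Lemma 10(a) and (4.6).

(c) We have $\eta_t\subset\bigcup_uA^u_t$. Split the initial particles into $n$ sets with at most one particle per site, and apply Lemma 10(b) to each set. $\blacksquare$

### 6.2 Theorem 1(a) and (b)

Let $q_*$ be the smallest positive value of $q$, and put $\vartheta=\varepsilon_0/q_*$. We may assume $\vartheta\le1/3$. Since $f$ is either $0$ or lies in $[q_*,1]$,
$$\tilde c:=c-(1-\vartheta)f\in[0,2\vartheta].$$
So the spin system can be built from two kinds of independent Poisson events at each site $x$.

- At rate $(1-\vartheta)q(y)$, the site copies the spin at $x+y$.
- At rate $2\vartheta$, it draws $Z$ uniformly from $[0,2\vartheta]$ and flips if $Z<\tilde c(x,\xi)$.

Given $Z$, the new spin is a neutral function of the $k=2R+1$ spins around $x$. This is because $\tilde c$ is type-symmetric and vanishes at $\mathbf 0$. Rescale time by the factor $1-\vartheta$, which affects only constants, and put $\varepsilon=2\vartheta/(1-\vartheta)$.

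Tracing the Poisson events backwards from time $t$ produces the genealogy with $\lambda=\infty$. Thus, for finite $\Lambda$,
$$(\xi_t(x))_{x\in\Lambda}\overset d=(\Phi^x_t(\xi_0))_{x\in\Lambda},\tag{6.1}$$
where the variable of a particle at site $y$ is given the value $\xi_0(y)$.

The upper bound in (a) now follows from (5.1). It shows that every invariant law gives probability zero to $\{\xi(x)\ne\xi(y)\}$.

For the product law, Lemma 10(c) gives $P(\xi_t(0)\ne\xi_t(d))\ge\theta(1-\theta)$. The left side is at most $d\,P(\xi_t(0)\ne\xi_t(1))$, which proves the lower bound.

For (b), note that $\Phi_t^x(\xi_0)=1$ requires a particle of $A^x_t$ on one of the $n$ sites where $\xi_0=1$. Apply Lemma 10(b) and let $\Lambda\uparrow\mathbb Z$. $\blacksquare$

### 6.3 Theorem 1(c)

**Lemma 11.** *Consider an admissible system with $c\ge f/2$, started from $H_0$. If $C_*=\sup_tEI(\xi_t)$ is finite, then $H_0$ is positive recurrent modulo translations.*

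*Proof.* On the locally compact space of nonconstant configurations, define
$$\mu_T=\frac1T\int_0^T\sum_{x\in\mathbb Z}P\big(\xi_t(x+\cdot)\in\cdot\,\big)\,dt.$$
These measures are translation invariant, and $\mu_T(\xi(0)\ne\xi(1))\le C_*$. So they have a vague limit $\mu_\infty$ along some sequence $T\to\infty$. Let $\mathcal O$ be the countable set of configurations with a finite odd number of interfaces.

We first show that $\mu_\infty(\mathcal O)>0$. For $L>\ell$, let $B(\ell,L)$ be the cylinder event that there is an interface at $0$, an odd number of interfaces in $[0,\ell]$, and no other interface in $[-L,L]$. As $L\to\infty$, these events decrease to a subset of $\mathcal O$.

Suppose that $\mu_\infty(\mathcal O)=0$. Let $n=\lceil2C_*\rceil$ and $L_0=1$. Choose $L_j>nL_{j-1}$ successively so that $B_j=B(nL_{j-1},L_j)$ satisfies $\mu_\infty(B_j)<1/(2n)$ for $1\le j\le n$.

With probability at least $1/2$, $I(\xi_t)\le n$. In that case there is a $j\le n$ such that no spacing between consecutive interfaces lies in $(L_{j-1},L_j]$. Cutting at the spacings larger than $L_j$ splits the interfaces into groups of diameter at most $nL_{j-1}$. Some group is odd, so some translate of $\xi_t$ lies in $B_j$. Hence $\sum_j\mu_T(B_j)\ge1/2$ for all $T$. The sets $B_j$ are compact and open, so the same holds for $\mu_\infty$. This is a contradiction.

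Next let $\mathsf P_s$ be the transition semigroup, and let $B$ be a cylinder event containing no constant configuration. Then $\int\mathsf P_s1_B\,d\mu_T-\mu_T(B)\to0$ as $T\to\infty$. Since $\mathsf P_s1_B$ is continuous and nonnegative, it follows that $\int\mathsf P_s1_B\,d\mu_\infty\le\mu_\infty(B)$. Shrinking $B$ to a point $\xi'\in\mathcal O$ gives
$$\sum_{\xi\in\mathcal O}\mu_\infty(\{\xi\})\,\mathsf P_s(\xi,\xi')\le\mu_\infty(\{\xi'\}).$$

Give each translation class in $\mathcal O$ the mass of one of its members. This defines a subinvariant measure for the process on $\mathcal O$ modulo translations, with total mass in $(0,C_*]$. The process never leaves $\mathcal O$, so this finite measure is invariant. Hence some state is positive recurrent, and so is every state accessible from it.

By type symmetry, we may take this state to have ones far to the left. If $q(y)>0$ for some $y>0$, the rightmost one can always flip. Otherwise the leftmost zero can always flip. Repeating such flips leads to a translate of $H_0$. $\blacksquare$

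It remains to bound $EI(\xi_t)$. Fix $t\ge0$, and let $s>0$ be such that $s+t$ is an integer. Let $\xi_{s,t}$ be obtained from $H_0$ by running the pure voter model for time $s$, and then the perturbed system for time $t$. Its genealogy is the system with cutoff on the time interval $[-t,s]$. By translation invariance,
$$EI(\xi_{s,t})=E\Gamma_s,\qquad\Gamma_s=\#\{i:\Phi_s^0(H_i)\ne\Phi_s^1(H_i)\},$$
where the genealogy starts from sites $0$ and $1$ at time $T_0=-t$.

Let $n_*=\min\{n:T_n\ge s\}$. If both particles are resolved at time $s$, then $T_{n_*}=s$ and $\Gamma_s=|D_{n_*}|$. By Lemma 9, this event contributes at most $C$ to $E\Gamma_s$, uniformly in $s$ and $t$.

Otherwise, by (2.1), at least three particles are alive at time $s$. For fixed $t$ this has probability $O(s^{-7/5})$, by the argument for (4.1). By neutrality, $\Gamma_s$ is at most the diameter of the set of particles, and for fixed $t$ this diameter has $L^2$ norm $O(\sqrt s)$. By Cauchy–Schwarz, this event contributes $O(s^{-1/5})$. Therefore
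$$\limsup_{s\to\infty}EI(\xi_{s,t})\le C\qquad\text{for every }t\ge 0.\tag{6.2}$$

Take $t=0$ first. For the voter model, the expected number of interfaces at time $s$ is the expected distance between two coalescing walks. Their difference is a martingale, so this expectation is nondecreasing in $s$, and by (6.2) it is bounded. By Lemma 11, the probability that the voter model is at a translate of $H_0$ at time $s$ converges to some $\pi_0>0$, depending only on $q$.

For general $t$, the Markov property at time $s$ and (6.2) now give $\pi_0\,EI(\xi_t)\le C$. A second application of Lemma 11 completes the proof. $\blacksquare$
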